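\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\Q{\mathbf{Q}}
\newcommand\CC{\mathbf{C}}
\newcommand\TT{\mathbf{T}}
\newcommand\E{\mathbf{E}}
\renewcommand\P{\mathbf{P}}
\newcommand\eps{\varepsilon}
\newcommand\SL{\operatorname{SL}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dist{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{problem}[subsection]{Problem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{claim}[subsection]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\title[Inhomogeneous walks on the torus]{Equidistribution of inhomogeneous random walks on the torus}
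\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the failure of equidistribution for compositions of independent affine maps of the torus whose laws change with time. The linear parts are uniformly non-degenerate and the translations are arbitrary. As a consequence, the theorem of Bourgain, Furman, Lindenstrauss and Mozes holds without stationarity, with the sharp exponent.
\end{abstract}

\maketitle

\section{Introduction}\label{section:introduction}

Let $d\ge 2$ and $\TT^d=\R^d/\Z^d$. Let $\gamma_1,\gamma_2,\dots$ be independent random affine maps
$$\gamma_i(x)=g_ix+u_i,\qquad g_i\in \SL_d(\Z),\ u_i\in\TT^d,$$
where $u_i$ may depend on $g_i$. Given a starting point $X_0$ independent of these maps, we study the walk
$$X_n:=\gamma_n\cdots\gamma_1(X_0).$$
We say that it \emph{equidistributes} if the law of $X_n$ converges to the Haar measure. With $e(t)=e^{2\pi it}$, this means that $\E\, e(\langle a,X_n\rangle)\to0$ for every non-zero $a\in\Z^d$. The natural scale of the problem is set by
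$$\lambda_n:=\E\log\|g_n\cdots g_1\|.$$

When the steps are linear and identically distributed, the fundamental result is due to Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}.

\begin{theorem}[homogeneous linear walks]\label{theorem:BFLM}
Assume that $u_i=0$, that the $g_i$ have a common law with $\E\|g_1\|^\alpha<\infty$ for some $\alpha>0$, and that its support generates a strongly irreducible semigroup with a proximal element. For every $\eps>0$ there is $C$ with the following property. If $X_0=x$, $0\ne a\in\Z^d$, $0<t\le1/2$ and
\begin{equation}\label{eqn:large}
|\E\, e(\langle a,X_n\rangle)|\ge t,\qquad n\ge C\log(|a|/t),
\end{equation}
then $x$ is within $e^{-\lambda_n+\eps n}$ of a rational point of denominator at most $(|a|/t)^C$.
\end{theorem}

Proximality was later removed by He and de Saxc\'e \cite{HS} (see also \cite[Appendix B]{HLL2}). Translations were added by Boyer \cite{Boyer} under a Diophantine condition, and then by He, Lakrec and Lindenstrauss \cite{HLL}, who proved a quantitative form of the following.

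\begin{theorem}[homogeneous affine walks]\label{theorem:HLL}
Assume that the $\gamma_i$ have a common finitely supported law, with linear parts as in Theorem \ref{theorem:BFLM}. Then the walk from any point either equidistributes or is confined to a finite set.
\end{theorem}

For the almost sure equidistribution of trajectories, and for other homogeneous spaces, we refer to Benoist and Quint \cite{BQ}.

\subsection{Inhomogeneous results}
All of these theorems use the same law at every step. Once the law varies, there is in general no Lyapunov exponent and no Furstenberg measure. Gorodetski and Kleptsyn have developed a non-stationary theory of random matrix products \cite{GK1} and a non-stationary ergodic theorem \cite{GK2}, and Monakov \cite{Mon} has proved equidistribution for non-stationary random isometries. To our knowledge the corresponding question for the torus has remained open, even for linear maps drawn from two laws in an arbitrary order.

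\begin{problem}\label{problem:main}
Decide when $X_n$ equidistributes, and how fast, if the $\gamma_i$ are not identically distributed.
\end{problem}

It is not enough that each law, used alone, gives an equidistributing walk.

\begin{example}\label{example:main}
There are two new obstructions.
\begin{itemize}
\item Let $h=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $v=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Let $g_i$ be uniform on $\{h,hv\}$ for odd $i$ and on $\{h^{-1},vh^{-1}\}$ for even $i$, and let $u_i=0$. Both sets generate $\SL_2(\Z)$, but $g_{2n}\cdots g_1$ is a power of $v$, so $X_{2n}$ stays on a circle.
\item Let $y_0,y_1,\dots$ be any points and let $\gamma_i(x)=g_i(x-y_{i-1})+y_i$. The walk from $y_0$ is then deterministic, although the maps used at any one step need not have a common finite orbit.
\end{itemize}
\end{example}

The first example shows that the hypothesis has to be placed on the quotients of the steps.

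\begin{definition}[admissible set]
A finite set $S\subset\SL_d(\Z)$ is \emph{admissible} if every finite index subgroup of
$$\Gamma_S:=\langle s^{-1}s' : s,s'\in S\rangle$$
acts irreducibly on $\CC^d$.
\end{definition}

This holds, for instance, if $\Gamma_S$ is strongly irreducible on $\R^d$ and contains a proximal element. Throughout the paper we assume that there are constants $\alpha,L,p_0>0$ such that, for every $i$,
\begin{equation}\label{eqn:H}
\E\|g_i\|^\alpha\le L\quad\text{and}\quad S_i:=\{s:\P(g_i=s)\ge p_0\}\text{ is admissible.}
\end{equation}
The Zariski closures of the groups $\Gamma_{S_i}$ may change from step to step, and nothing is assumed about the $u_i$. Under \eqref{eqn:H} we solve Problem \ref{problem:main}.

\begin{theorem}[inhomogeneous linear walks]\label{theorem:linear}
Assume \eqref{eqn:H}, and let $u_i=0$ and $X_0=x$.
\begin{enumerate}
\item For every $\eps>0$ there is $C=C(d,\alpha,L,p_0,\eps)$ with the following property. If \eqref{eqn:large} holds with $0\ne a\in\Z^d$ and $0<t\le1/2$, then $x$ is within $e^{-\lambda_n+\eps n}$ of a rational point of denominator at most $(|a|/t)^C$.
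\item If $x\notin\Q^d/\Z^d$, then the walk equidistributes. Moreover, almost every trajectory $(X_n)$ is uniformly distributed in $\TT^d$.
\end{enumerate}
\end{theorem}

By Lemma \ref{lemma:growth} below, $\lambda_n$ is of order $n$, and a walk which starts within $e^{-\lambda_n-\eps n}$ of $0$ is still close to $0$ at time $n$ with high probability. So the exponent in (1) is sharp.

For affine walks, the second obstruction in Example \ref{example:main} is the only one, up to torsion points and a summable chance of escape.

\begin{theorem}[inhomogeneous affine walks]\label{theorem:affine}
Assume \eqref{eqn:H} and let $X_0=x$. The following are equivalent.
\begin{enumerate}
\item The walk does not equidistribute.
\item $\inf_n\max_y\P(X_n=y)>0$.
\item There are an integer $q\ge1$ and points $y_0=x,y_1,y_2,\dots$ of $\TT^d$ such that
$$\prod_{k\ge1}\P\big(\gamma_k(y_{k-1})\in y_k+q^{-1}\Z^d\big)>0.$$
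\end{enumerate}
\end{theorem}

For identically distributed steps satisfying \eqref{eqn:H}, this removes the finite support assumption from Theorem \ref{theorem:HLL}.

\begin{corollary}\label{cor:iid}
If the $\gamma_i$ have a common law and satisfy \eqref{eqn:H}, then the walk from $x$ either equidistributes or stays almost surely in $x+q^{-1}\Z^d$ for some $q$.
\end{corollary}

\subsection{Method of proof}
Both theorems come from an inverse result: a large Fourier coefficient forces the walk to shadow a moving finite set.

\begin{theorem}[inverse theorem]\label{theorem:inverse}
Assume \eqref{eqn:H}. For every $\eps>0$ there is $C=C(d,\alpha,L,p_0,\eps)$ with the following property. Let $X_0$ have any law, and assume \eqref{eqn:large} with $0\ne a\in\Z^d$ and $0<t\le1/2$. Then there are deterministic sets $F_k\subset\TT^d$ with $|F_k|\le(|a|/t)^C$ such that, with probability at least $t/2$,
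$$\dist(X_k,F_k)\le \exp\big(-\E\log\|g_n\cdots g_{k+1}\|+\eps(n-k)\big)$$
for all $0\le k\le n-C\log(|a|/t)$.
\end{theorem}

The proof has three steps.
\begin{enumerate}
\item We show that $g_n\cdots g_1$ avoids thin neighborhoods of affine hyperplanes in the space of matrices. Only the two ends of the product are used, which is why no limiting object is needed. This one estimate yields all the facts about matrix products used later.
\item We deduce Fourier decay for matrix coefficients. It follows that, shortly before time $n$, the walk is concentrated near a well separated set.
\item We go back in time, shrinking the neighborhoods without increasing their number.
\end{enumerate}

The plan of the last two steps is that of \cite{BFLM}, with the use of the matrix algebra introduced in \cite{HS} and the treatment of translations from \cite{HLL}. We rely on two deep results: the expansion theorem of Salehi Golsefidy and Varj\'u (Theorem \ref{theorem:SGV}) and a sum-product estimate of He and de Saxc\'e (Theorem \ref{theorem:HS}). Apart from standard facts, everything else is proved here.

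\medskip
{\bf Notation.} We write $|\cdot|$ for the Euclidean norm on $\R^d$ and for the distance to $0$ on $\TT^d$, and $\|\cdot\|$ for the operator norm on the matrix algebra $M_d(\R)$. The closed $r$-neighborhood of a set $F$ is $F^{(r)}$. For an interval of integers $I=[i,j]$ we put
$$g_I=g_j\cdots g_i,\qquad \gamma_I=\gamma_j\cdots\gamma_i,\qquad \lambda_I=\E\log\|g_I\|.$$
The positive constants $c,C$ may change from line to line. They, and the constants in $O(\cdot)$ and $\ll$, depend only on $d,\alpha,L,p_0$ and on any indicated subscripts. In particular all estimates are uniform in the position of $I$.

Sections \ref{section:1}, \ref{section:2} and \ref{section:3} carry out the three steps. We prove Theorem \ref{theorem:linear} in Section \ref{section:linear}, and Theorem \ref{theorem:affine} with its corollary in Section \ref{section:affine}.

\section{Proof of Theorem \ref{theorem:inverse}: first step}\label{section:1}

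Our goal here is Theorem \ref{theorem:holder} and two of its consequences. Put $\Lambda=\max\{1,(1+\log L)/\alpha\}$. Since $\E\|g_I\|^\alpha\le L^{|I|}$, we have $\lambda_I\le\Lambda|I|$ and
\begin{equation}\label{eqn:tail}
\P(\|g_I\|\ge e^{\Lambda\ell})\le e^{-\ell}\quad\text{for all real }\ell\ge|I|.
\end{equation}
Recall also that $\|g^{-1}\|\le\|g\|^{d-1}$ for $g\in\SL_d(\R)$.

We use the following case of \cite[Theorem 1]{SGV}, stated in spectral form.

\begin{theorem}\label{theorem:SGV}
Let $\Gamma\le\SL_d(\Z)$ be generated by a finite symmetric set $\Sigma$, and assume that the identity component of its Zariski closure is perfect. There is $c_\Sigma>0$ such that for every large prime $p$, and every vector $\phi$ in a unitary representation of the reduction of $\Gamma$ modulo $p$,
$$\sum_{s\in\Sigma}\|s\phi-\phi\|^2\ge c_\Sigma\|\phi-\Pi\phi\|^2,$$
where $\Pi$ is the orthogonal projection onto the invariant vectors.
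\end{theorem}

This applies to $\Gamma_S$ when $S$ is admissible, because a connected algebraic subgroup of $\SL_d$ which is irreducible on $\CC^d$ is semisimple. Every $s\in S_i$ satisfies $\|s\|^\alpha\le L/p_0$, so only finitely many sets occur among the $S_i$.

\begin{claim}\label{claim:atoms}
Let $W,W'$ be proper affine subspaces of $M_d(\Q)$, and assume that $W$ contains an invertible matrix. Then $\P(g_IW'=W)\le2e^{-c|I|}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:atoms}]
We first check that $W$ has an infinite orbit under $\Gamma_S$ for every admissible $S$. Otherwise a finite index subgroup $\Gamma'$ preserves $W$, and hence its direction $W_0=W-W$. By Burnside's theorem $\Gamma'$ spans $M_d(\Q)$, so $W_0$ is a proper left ideal. Therefore all elements of $W_0$ vanish on a common vector $v\ne0$. If $h\in W$ is invertible, then $gh-h\in W_0$ for all $g\in\Gamma'$. So $\Gamma'$ fixes $hv\neq0$, which contradicts irreducibility.

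Let $k=\dim W$. Represent $W$ by the two primitive vectors $\pm w\in\bigwedge^{k+1}(M_d(\Z)\oplus\Z)$ which correspond to the linear span of $W\times\{1\}$. Let $\Omega$ be the set of vectors obtained in this way from all $k$-dimensional affine subspaces containing an invertible matrix. The group $\SL_d(\Z)$ acts on $\Omega$, and all orbits of each $\Gamma_{S_i}$ are infinite.

Consider the operator $P_i\phi=\E(g_i\phi)$ on $\ell^2(\Omega)$. As in \cite[Section 3]{Ng}, the loss of $\ell^2$ norm in a step controls the failure of invariance under quotients of steps. Namely, if $g_i'$ is an independent copy of $g_i$, then
$$\|\phi\|_2^2-\|P_i\phi\|_2^2=\frac12\E\|g_i\phi-g_i'\phi\|_2^2\ge\frac{p_0^2}{2}\sum_{s,s'\in S_i}\|s^{-1}s'\phi-\phi\|_2^2 .$$
Let $\phi$ be finitely supported, and push it forward by reduction modulo a large prime $p$. This changes neither $\|\phi\|_2$ nor the last sum. The orbits modulo $p$ which meet the support have size tending to infinity with $p$, so the projection onto the invariant functions tends to $0$. By Theorem \ref{theorem:SGV}, the last sum is at least $c\|\phi\|_2^2$.

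Hence $\|P_i\|\le e^{-c}$ for all $i$. It follows that $\P(g_Iw'=w)\le e^{-c|I|}$ for all $w,w'\in\Omega$.
\end{proof}

We pass from atoms to subspaces by induction on the dimension; compare the subspace avoidance results of \cite{GK1}.

\begin{lemma}\label{lemma:subspace}
For every proper affine subspace $W$ of $M_d(\Q)$ we have $\P(g_I\in W)\ll e^{-c|I|}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:subspace}]
We induct on $k=\dim W$, starting from the empty set. We may assume that $W$ contains an invertible matrix. Split $I$ into two consecutive intervals $J,K$ of lengths at least $\lfloor|I|/2\rfloor$, so that $g_I=g_Kg_J$. By induction, $g_J$ lies in any given affine subspace of dimension less than $k$ with probability at most $\zeta$, where $\zeta\ll e^{-c|I|}$.

Let $0<\eta\le1$ satisfy $\eta^2\ge5\zeta$. Call a $k$-dimensional affine subspace $W'$ \emph{heavy} if $\P(g_J\in W')\ge\eta$. If there were $N=\lceil2/\eta\rceil\le3/\eta$ heavy subspaces, inclusion-exclusion would give
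$$1\ge N\eta-N^2\zeta/2\ge2-9/10,$$
which is false. So there are fewer than $3/\eta$ of them. We condition on $g_K$ and distinguish whether $g_K^{-1}W$ is heavy. By Claim \ref{claim:atoms},
$$\P(g_I\in W)\le\eta+6\eta^{-1}e^{-c|K|}.$$
For large $|I|$ we may take $\eta=\max\{\sqrt{5\zeta},e^{-c|K|/2}\}$.
\end{proof}

\begin{theorem}\label{theorem:holder}
There is $0<\kappa\le1$ such that for every non-zero $A\in M_d(\R)$, every $b\in\R$ and every $\rho\ge e^{-|I|}$,
$$\P\big(|\tr(Ag_I)-b|\le\rho\|A\|\|g_I\|\big)\ll\rho^\kappa .$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theorem:holder}]
Put $B=d^2\Lambda$. We first show that for every interval $J$ of length $\ell$, uniformly in $A\neq0$ and $b$,
\begin{equation}\label{eqn:slab}
\P\big(|\tr(Ag_J)-b|\le e^{-B\ell}\|A\|\big)\ll e^{-c\ell}.
\end{equation}
The matrices of norm at most $e^{\Lambda\ell}$ in this slab form a convex set of volume $O(e^{-\Lambda\ell})$. A non-degenerate simplex with vertices in $M_d(\Z)$ has volume at least $1/(d^2)!$. So for large $\ell$ the integer points of this convex set lie in a proper affine subspace of $M_d(\Q)$. Now \eqref{eqn:slab} follows from Lemma \ref{lemma:subspace} and \eqref{eqn:tail}.

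We may assume $\rho<1$. Let $\ell=\lfloor\log(1/\rho)/(2B+2\Lambda)\rfloor\le|I|/2$. Write $g_I=g_Kg_Mg_J$, where $J$ and $K$ consist of the first and last $\ell$ indices of $I$, and condition on $g_M$. Choose unit vectors $u,v$ with $|g_M^Tu|=\|g_M\|$ and $|Av|=\|A\|$. Then
$$u^Tg_Mg_JAv=\tr\big((Avu^Tg_M)g_J\big),\qquad\|Avu^Tg_M\|=\|A\|\|g_M\|.$$
By \eqref{eqn:slab}, outside an event of probability $O(e^{-c\ell})$ we have
$$\|g_Mg_JA\|\ge e^{-B\ell}\|A\|\|g_M\|.$$
Next condition on $g_J$ too, and apply \eqref{eqn:slab} to $\tr(Ag_I)=\tr((g_Mg_JA)g_K)$. Finally, bound $\|g_J\|$ and $\|g_K\|$ by \eqref{eqn:tail}. Outside an event of probability $O(e^{-c\ell})$ we obtain
$$|\tr(Ag_I)-b|>e^{-2B\ell}\|A\|\|g_M\|\ge e^{-2(B+\Lambda)\ell}\|A\|\|g_I\|\ge\rho\|A\|\|g_I\|.\qedhere$$
\end{proof}

The next lemma replaces the Lyapunov exponent. For results of this type under other hypotheses, see \cite{GK1}.

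\begin{lemma}\label{lemma:growth}
There are $C_0,c_0>0$ such that the following hold.
\begin{enumerate}
\item For every unit vector $v$ we have $\E\log|g_Iv|\ge\lambda_I-C_0$. For adjacent intervals $I,J$ we have $0\le\lambda_I+\lambda_J-\lambda_{I\cup J}\le C_0$.
\item If $|I|$ is large, then $\lambda_I\ge c_0|I|$.
\item For every $\eps>0$ we have $\P\big(\big|\log\|g_I\|-\lambda_I\big|>\eps|I|\big)\ll_\eps e^{-c_\eps|I|}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:growth}]
For a unit vector $v$ let $D=\log(\|g_I\|/|g_Iv|)$, so that $0\le D\le d\log\|g_I\|$. Theorem \ref{theorem:holder}, applied to the first coordinate of $g_Iv$, gives $\P(D\ge y)\ll e^{-\kappa\min\{y,|I|\}}$. For $y\ge d\Lambda|I|$, \eqref{eqn:tail} gives $\P(D\ge y)\le e^{-y/(d\Lambda)}$. Hence $\P(D\ge y)\ll e^{-\kappa y/(d\Lambda)}$ for all $y\geq0$, and
\begin{equation}\label{eqn:defect}
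\E\, e^{cD}\le C\quad\text{uniformly in $I$ and $v$.}
\end{equation}
This proves the first part of (1). If $I$ precedes $J$, then $\|g_J\|\|g_I\|\ge\|g_Jg_I\|\ge|g_Jv|\,\|g_I\|$ for a unit vector $v$ which depends only on $g_I$. This gives the second part.

There are $O(R^{d^2})$ integer matrices of norm at most $R$, and by Lemma \ref{lemma:subspace} each has probability $O(e^{-c|I|})$. So $\|g_I\|$ is exponentially large with probability at least $1/2$. Since $\|g_I\|\ge1$, this proves (2).

For (3), cut $I$ into $r=\lceil|I|/\ell\rceil$ consecutive blocks $J_j$ of length at most $\ell$. Following one vector through the blocks, we get
$$0\le\sum_j\log\|g_{J_j}\|-\log\|g_I\|\le\sum_jD_j,$$
where each $D_j$ satisfies \eqref{eqn:defect} conditionally on the earlier blocks. Thus
$$\P\Big(\sum_jD_j>\eps|I|/3\Big)\le C^re^{-c\eps|I|/3},\qquad\Big|\sum_j\lambda_{J_j}-\lambda_I\Big|\le C_0r.$$
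Fix $\ell$ large in terms of $\eps$. For large $|I|$ the first bound is then exponentially small, and the second is at most $\eps|I|/3$. It remains to apply Bernstein's inequality to the independent variables $\log\|g_{J_j}\|\ge0$, which satisfy $\E\|g_{J_j}\|^\alpha\le L^\ell$.
\end{proof}

We end with a drift inequality in the style of Eskin and Margulis \cite{EM}. Its homogeneous version is in \cite[Section 4]{HLL}.

\begin{lemma}\label{lemma:drift}
For every $\eps>0$ there is $0<\theta<1$ such that for all intervals $I$ and all non-zero $z\in\TT^d$,
$$\E|g_Iz|^{-\theta}\ll_\eps e^{-\theta(\lambda_I-\eps|I|)}|z|^{-\theta}+1.$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:drift}]
Let $v\in\R^d$ be a shortest lift of $z$, and let $g\in\SL_d(\Z)$. If $|gv|\le1/2$, then $|gz|=|gv|$. Otherwise $|z|>1/(2\|g\|)$, so $|gz|\ge|z|/\|g^{-1}\|\ge1/(2\|g\|^d)$. In both cases
$$|gz|^{-\theta}\le|gv|^{-\theta}+(2\|g\|^d)^\theta .$$
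Fix $\ell$ so large that $\eps\ell\ge C_0+1$ and that $\lambda_J\ge C_0+2$ whenever $|J|=\ell$. Let $|J|\le\ell$ and $Y=\log(|g_Jv|/|v|)$, so that $|Y|\le d\log\|g_J\|$. For $\theta\le\alpha/(2d)$, Taylor's formula and Lemma \ref{lemma:growth}(1) give
$$\E\, e^{-\theta Y}\le1-\theta(\lambda_J-C_0)+O_\ell(\theta^2).$$
Taking $\theta$ small in terms of $\ell$, we obtain
$$\E|g_Jz|^{-\theta}\le e^{-\theta(\lambda_J-C_0-1)}|z|^{-\theta}+O_\ell(1).$$
Cut $I$ into blocks of length $\ell$, the first possibly shorter, and iterate. Every multiplier after the first is at most $e^{-\theta}$, so the additive terms sum to $O_\eps(1)$. Since $\sum_J\lambda_J\ge\lambda_I$, the product of all multipliers is $O(e^{-\theta(\lambda_I-\eps|I|)})$.
\end{proof}

\section{Proof of Theorem \ref{theorem:inverse}: second step}\label{section:2}

In this section we turn a large Fourier coefficient into concentration near a separated set (Lemma \ref{lemma:granular}). We need \cite[Theorem 2.1]{HS} for the algebra $M_d(\R)$, in which multiplication by $x$ has determinant $(\det x)^d$.

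\begin{theorem}\label{theorem:HS}
Given $\kappa>0$, there are an integer $k\ge1$ and $0<\eps_0<1$ such that the following holds for every $0<\tau<\eps_0\kappa$ and all sufficiently small $\delta>0$. Let $H$ be a random element of $M_d(\R)$ such that
\begin{enumerate}
\item[(i)] $\P(\|H\|>\delta^{-\eps_0})\le\delta^\tau$;
\item[(ii)] $\P(|\det(H-x)|^d\le\delta^{\eps_0})\le\delta^\tau$ for all $x\in M_d(\R)$;
\item[(iii)] $\P(H\in W^{(\rho)})\le\delta^{-\eps_0}\rho^\kappa$ for all $\rho\ge\delta$ and all proper affine subspaces $W$.
\end{enumerate}
If $Z$ is a product of $k$ independent copies of $H$, then $|\E\, e(\xi(Z))|\le\delta^{\eps_0\tau}$ for every linear form $\xi$ of norm $\delta^{-1}$.
\end{theorem}

We take $\kappa$ from Theorem \ref{theorem:holder}, fix the resulting $k$ and $\eps_0$, and set
$$\sigma:=\min\{1/(4k),c_0\}.$$

\begin{lemma}\label{lemma:decay}
Let $\eps>0$, and let $m=|I|$ be large in terms of $\eps$. For all unit vectors $u,v$ and all $e^{\eps m}\le y\le e^{2\sigma m}$,
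$$\big|\E\, e\big(ye^{-\lambda_I}\langle u,g_Iv\rangle\big)\big|\le e^{-c_\eps m}.$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:decay}]
Cut $I$ into consecutive blocks $J_1,\dots,J_k$ of length at least $\lfloor m/k\rfloor$, and put $h_j=e^{-\lambda_{J_j}}g_{J_j}$. We must bound $\E\, e(\xi(h_k\cdots h_1))$, where $\xi$ is a linear form whose norm $\delta^{-1}$ lies between $y$ and $e^{kC_0}y$, by Lemma \ref{lemma:growth}(1). In particular $e^{-|J_j|}\le\delta\le e^{-\eps m}$.

Let $\eta=\eps_0/(2d^2)$. We condition each $h_j$ on the event $\delta^\eta\le\|h_j\|\le\delta^{-\eta}$. By Lemma \ref{lemma:growth}(3), this changes the expectation by $O_\eps(e^{-c_\eps m})$. The conditioned $h_j$ are still independent. By Theorem \ref{theorem:holder} they satisfy
\begin{equation}\label{eqn:nc}
\P(|f(h_j)-b|\le\rho)\ll(\delta^{-\eta}\rho)^\kappa
\end{equation}
for all linear forms $f$ of norm one, all $b\in\R$ and all $\rho\ge\delta$.

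Let $H_j$ be a sum of $d$ independent copies of $h_j$, minus $d$ further independent copies. The Fourier transform of its law is non-negative. As $\xi(h_k\cdots h_1)$ is linear in each variable, $k$ applications of Jensen's inequality give
\begin{equation}\label{eqn:jensen}
|\E\, e(\xi(h_k\cdots h_1))|^{(2d)^k}\le\E\, e(\xi(H_k\cdots H_1)).
\end{equation}

We check that each $H_j$ satisfies (i)--(iii) with $\tau=\eta\kappa/2^{d+1}$. Condition (i) holds because $\|H_j\|\le2d\delta^{-\eta}$. Condition (iii) follows from \eqref{eqn:nc} after conditioning on all summands but one.

For (ii), condition on the subtracted copies. We then have to bound
$$p=\P\big(|\det(x'+z_1+\dots+z_d)|\le\delta^{\eps_0/d}\big),$$
where $x'$ is fixed and the $z_i$ are independent copies of $h_j$. Take two independent copies $z_i^0,z_i^1$ of each $z_i$. By $d$ applications of the Cauchy--Schwarz inequality, with probability at least $p^{2^d}$ the event holds for all $2^d$ choices of superscripts. Taking the alternating sum, we then have
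$$|\Phi(z_1^1-z_1^0,\dots,z_d^1-z_d^0)|\le2^d\delta^{\eps_0/d}=(2\delta^{2\eta})^d,$$
where $\Phi(w_1,\dots,w_d)=\partial_{w_1}\cdots\partial_{w_d}\det$ is a fixed non-zero multilinear form.

On the other hand, let $\Psi$ be any non-zero multilinear form. Fix all its arguments but the first at unit vectors where its norm is attained. Then \eqref{eqn:nc} shows that
$$\|\Psi(z_i^1-z_i^0,\cdot,\dots,\cdot)\|>\rho\|\Psi\|$$
outside an event of probability $O((\delta^{-\eta}\rho)^\kappa)$. We use this $d$ times, with $\rho$ a large constant multiple of $\delta^{2\eta}$, and get $p^{2^d}\ll\delta^{\eta\kappa}$. So $p\le\delta^\tau$ for large $m$, which is (ii).

The $H_j$ have different laws, and we reduce to one law by averaging (a related device is used in \cite{BD} and \cite[Appendix B]{HLL2}). Let $H=H_j$ with $j$ uniform in $[1,k]$. Then $H$ also satisfies (i)--(iii). For the corresponding product $Z$, the number $\E\, e(\xi(Z))$ is the average of $k^k$ terms. Each is non-negative, as one sees by integrating first over a single factor. One of them is the right side of \eqref{eqn:jensen}. By Theorem \ref{theorem:HS}, that side is at most $k^k\delta^{\eps_0\tau}\le k^ke^{-\eps\eps_0\tau m}$.
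\end{proof}

We call a set \emph{$R$-separated} if its distinct points are at distance at least $R$.

\begin{lemma}\label{lemma:granular}
For every $\eps>0$ there is $\beta>0$ such that the following holds when $m=|I|$ is large in terms of $\eps$. Let $X$ be independent of $\gamma_I$, let $0\ne a\in\Z^d$, and assume that $|\E\, e(\langle a,\gamma_I(X)\rangle)|\ge e^{-\beta m}$. Put
$$r=|a|^{-1}e^{-\lambda_I},\qquad R=e^{\sigma m}r.$$
Then there is an $R$-separated set $F\subset\TT^d$ with $\P(X\in F^{(r)})\ge e^{-5d\eps m}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:granular}]
Put $t=e^{-\beta m}$, and define periodic functions on $\R^d$ by
$$\psi(x)=\E\, e(\langle a,\gamma_I(x)\rangle),\qquad\varphi(x)=\E\, e(\langle a,g_Ix\rangle).$$
The set $E=\{x\in\TT^d:|\psi(x)|\ge t/2\}$ satisfies $\P(X\in E)\ge t/2$. We show that $E$ is locally sparse.

Let $w$ be the convolution square of the indicator function of the ball of radius $1/2$. Then $w\ge0$, $\widehat w\ge0$, $w$ is supported in the unit ball, and $w\gg1$ on the ball of radius $1/2$. For every integer $j\geq1$, the Fourier coefficients of $|\psi|^{2j}$ are bounded in absolute value by those of $|\varphi|^{2j}$, which are non-negative and summable. Hence for every $x_0\in\R^d$,
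$$\int w\Big(\frac{x-x_0}{4R}\Big)|\psi(x)|^{2j}dx\le\int w\Big(\frac{x}{4R}\Big)|\varphi(x)|^{2j}dx .$$
By Lemma \ref{lemma:decay}, $|\varphi(x)|\le e^{-c_\eps m}$ for $e^{\eps m}r\le|x|\le4R$. Fix $j$ with $2jc_\eps\ge d\sigma$. We obtain
\begin{equation}\label{eqn:moment}
\int_{|x-x_0|\le2R}|\psi(x)|^{2j}dx\ll e^{d\eps m}r^d .
\end{equation}

Let $r_*=e^{-2\eps m}r$. If $|x-x'|\le r_*$, then by Lemma \ref{lemma:growth}(3)
$$|\psi(x)-\psi(x')|\le2\pi e^{-\eps m}+2\P(\|g_I\|>e^{\lambda_I+\eps m})\le t/4,$$
provided that $\beta$ is small and $m$ is large. So $|\psi|\ge t/4$ on $E^{(r_*)}$.

Let $Y$ be a maximal $2r_*$-separated subset of $E$, so that $E\subset Y^{(r)}$. By \eqref{eqn:moment}, a ball of radius $R$ contains at most
$$O\big((4/t)^{2j}e^{3d\eps m}\big)\le e^{4d\eps m}$$
points of $Y$, again for small $\beta$ and large $m$. A greedy coloring therefore splits $Y$ into at most $e^{4d\eps m}$ sets which are $R$-separated. One of them, $F$, satisfies $\P(X\in F^{(r)})\ge te^{-4d\eps m}/2\ge e^{-5d\eps m}$.
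\end{proof}

\section{Proof of Theorem \ref{theorem:inverse}: third step}\label{section:3}

We first prove the following one-time version of Theorem \ref{theorem:inverse}.

\begin{theorem}[concentration of the initial law]\label{theorem:ball}
For every $\eps>0$ there is $C=C_\eps$ such that, if \eqref{eqn:large} holds with $0\ne a\in\Z^d$ and $0<t\le1/2$, then
$$\P\big(|X_0-y|\le e^{-\lambda_n+\eps n}\big)\ge(t/|a|)^C\quad\text{for some }y\in\TT^d.$$
\end{theorem}

The next lemma adapts the bootstrap of \cite[Section 7]{BFLM}.

\begin{lemma}\label{lemma:pullback}
For every $0<\eps\le1$ there is $\omega>0$ such that the following holds when $\ell=|J|$ is large in terms of $\eps$. Let $F$ be $R$-separated, where $8re^{d\Lambda\ell}\le R\le1$. Let $X$ be independent of $\gamma_J$, and assume that $\P(\gamma_J(X)\in F^{(r)})\ge\tau\ge e^{-\omega\ell}$. Put
$$r'=e^{-\lambda_J+\eps\ell}r,\qquad R'=e^{-\lambda_J-\eps\ell}R.$$
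Then there is an $R'$-separated set $F'$ with $|F'|\le|F|$ and $\P(X\in (F')^{(r')})\ge\tau^d/2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:pullback}]
Let $\phi_1,\dots,\phi_d$ be independent copies of $\gamma_J$, with linear parts $h_1,\dots,h_d$. We claim that with probability $1-O_\eps(e^{-c_\eps\ell})$,
\begin{equation}\label{eqn:good}
\max_i\|h_i\|\le\min\{e^{\Lambda\ell},\tfrac12e^{\lambda_J+\eps\ell}\},\qquad\max_i|h_iv|\ge2e^{\lambda_J-\eps\ell}|v|\ \text{ for all }v\in\R^d.
\end{equation}
Put $\eps'=\eps/(4d)$, and let $w_i$ be the first row of $h_i$. By \eqref{eqn:tail} and Lemma \ref{lemma:growth}(3) we may assume that $\|h_i\|\le e^{\Lambda\ell}$ and $|\log\|h_i\|-\lambda_J|\le\eps'\ell$. Apply Theorem \ref{theorem:holder} to the inner product of $w_i$ with a unit vector orthogonal to $w_1,\dots,w_{i-1}$. We may then also assume that each $w_i$ is at distance at least $e^{\lambda_J-2\eps'\ell}$ from the span of the earlier rows. The matrix with rows $w_i$ now has determinant at least $e^{d\lambda_J-2d\eps'\ell}$ in absolute value, and norm $O(e^{\lambda_J+\eps'\ell})$. So its least singular value is $\gg e^{\lambda_J-3d\eps'\ell}$, and \eqref{eqn:good} follows.

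Let $\nu$ be the law of $X$, and let $Y=\bigcap_i\phi_i^{-1}(F^{(r)})$. By Jensen's inequality $\E\,\nu(Y)\ge\tau^d$. If $\omega$ is small, we can therefore fix $\phi_1,\dots,\phi_d$ which satisfy both \eqref{eqn:good} and $\nu(Y)\ge\tau^d/2$. For $z\in F$ let
$$Y_z=\{x\in Y:|\phi_1(x)-z|\le r\}.$$

Let $x,x'\in Y_z$. Then $x-x'$ has a lift $v\in\R^d$ with $|h_1v|\le2r$. For every $i$ we get $|h_iv|\le2re^{d\Lambda\ell}\le R/4$. Hence $\phi_i(x)$ and $\phi_i(x')$ are within $r$ of the same point of $F$. As $R/4<1/2$, their distance in $\TT^d$ equals $|h_iv|$, and so $|h_iv|\le2r$. By \eqref{eqn:good}, $|x-x'|\le|v|\le r'$.

If instead $x\in Y_z$ and $x'\in Y_{z'}$ with $z\ne z'$, then $|x-x'|\ge(R-2r)/\|h_1\|\ge R'$. We obtain $F'$ by choosing one point from each non-empty $Y_z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:ball}]
We begin by fixing the constants, in the following order.
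\begin{itemize}
\item Take $\theta$ from Lemma \ref{lemma:drift} for the given $\eps$, and put $D=d(1+\Lambda)$.
\item Choose an integer $N\ge 16d\Lambda(D+3)/(\theta c_0\sigma)$.
\item Put $\eps_1=\min\{c_0/2,1/N\}$, and take $\omega$ from Lemma \ref{lemma:pullback} for $\eps_1$.
\item Choose $\eps_2>0$ such that, for all large $m$ and with $\ell:=\lfloor\sigma m/(4d\Lambda)\rfloor$,
\begin{equation}\label{eqn:mass}
(e^{-5d\eps_2m}/2)^{d^N}\ge\max\{e^{-\omega\ell},e^{-m}\}.
\end{equation}
Take $\beta$ from Lemma \ref{lemma:granular} for $\eps_2$.
\end{itemize}
Now let $m=\lceil K\log(|a|/t)\rceil$, where $K$ is large in terms of these constants. Then $m$ is large, $t\ge e^{-\beta m}$ and $|a|\le e^m$. Put $n'=n-m-N\ell$. If the constant $C$ in \eqref{eqn:large} is large, then $n'\ge1$ and $\Lambda(n-n')\le\eps n$.

Apply Lemma \ref{lemma:granular} to the last $m$ steps. We obtain $r_0\ge e^{-(1+\Lambda)m}$, $R_0=e^{\sigma m}r_0\le1$ and an $R_0$-separated set whose $r_0$-neighborhood contains $X_{n-m}$ with probability at least $e^{-5d\eps_2m}$. This set has $O(R_0^{-d})$ points, hence at most $e^{Dm}$.

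Next apply Lemma \ref{lemma:pullback} with $\eps_1$ to the preceding $N$ blocks of length $\ell$, going backwards in time. Its hypotheses persist. Indeed, each application decreases $R$, and it divides $R/r$ by $e^{2\eps_1\ell}$. So this ratio stays above
$$e^{\sigma m-2\ell}\ge e^{\sigma m/2}\ge8e^{d\Lambda\ell}.$$
The probabilities stay above the left side of \eqref{eqn:mass}. Each application also multiplies $r$ by at most $e^{-c_0\ell/2}$. By the choice of $N$ we end with a set $F$ and a radius $r$ such that
$$|F|\le e^{Dm},\qquad r^\theta\le e^{-(D+3)m},\qquad\P(X_{n'}\in F^{(r)})\ge e^{-m},$$
and the balls of radius $r$ around the points of $F$ are disjoint.

Let $X_0'$ be an independent copy of $X_0$, and move both points by the same map $\gamma_{[1,n']}$. By the Cauchy--Schwarz inequality, they land in the same ball with probability at least $e^{-2m}/|F|$. Hence
$$\P\big(|g_{[1,n']}(X_0-X_0')|\le2r\big)\ge e^{-(D+2)m}.$$
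Let $\rho=e^{-\lambda_{n'}+\eps n'}$. If $|z|>\rho$, then Lemma \ref{lemma:drift} and Markov's inequality give
$$\P(|g_{[1,n']}z|\le2r)\ll_\eps r^\theta\le e^{-(D+3)m}.$$
Therefore $\P(|X_0-X_0'|\le\rho)\ge e^{-(D+2)m}/2$. So some ball of radius $\rho$ contains $X_0$ with at least this probability, which is at least $(t/|a|)^C$. Finally $\lambda_{n'}\ge\lambda_n-\Lambda(n-n')$, so $\rho\le e^{-\lambda_n+2\eps n}$. Replacing $\eps$ by $\eps/2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:inverse}]
For $0\le k\le n$ let
$$\psi_k(x)=\E\, e(\langle a,\gamma_{[k+1,n]}(x)\rangle),\qquad E_k=\{x:|\psi_k(x)|\ge t/2\}.$$
The sequence $\psi_k(X_k)$ is a martingale bounded by $1$, and its mean has modulus at least $t$. Stop it at the first $k$ with $X_k\notin E_k$. This shows that
$$\P(X_k\in E_k\text{ for all }0\le k\le n)\ge t/2.$$

It remains to cover $E_k$ when $n-k\ge C\log(|a|/t)$. Split $E_k$ into six parts, on each of which the argument of $\psi_k$ lies in an arc of length $\pi/3$. Put $\rho=\exp(-\lambda_{[k+1,n]}+\eps(n-k)/2)$, and let $Y$ be a maximal $3\rho$-separated subset of a non-empty part. The average of $\psi_k$ over $Y$ has modulus at least $t/4$.

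Apply Theorem \ref{theorem:ball} to the steps $k+1,\dots,n$, started from the uniform law on $Y$. A ball of radius $\rho$ contains at most one point of $Y$, so $|Y|\le(4|a|/t)^{O_\eps(1)}$. The union $F_k$ of these sets $Y$ satisfies $E_k\subset F_k^{(3\rho)}$, and $3\le e^{\eps(n-k)/2}$ if $C$ is large.
\end{proof}

Irreducibility over $\CC$ allowed us to work in the full matrix algebra at all times. In the homogeneous case, irreducibility over $\R$ is enough \cite{HS,HLL2}. Our argument does not cover that case, because the algebra spanned by the quotients of the steps could then change with time.

\begin{conjecture}
Theorem \ref{theorem:inverse} remains true if $\CC^d$ is replaced by $\R^d$ in the definition of an admissible set.
\end{conjecture}

\section{The Bourgain--Furman--Lindenstrauss--Mozes bound for inhomogeneous walks}\label{section:linear}

We prove Theorem \ref{theorem:linear}, beginning with (1). Let $C_1$ be the constant of Theorem \ref{theorem:ball}, and put $\tau=(t/|a|)^{C_1}$ and $\ell=\lceil K\log(|a|/t)\rceil$, where $K$ is large in terms of $C_1$. If $C$ is large, then Theorem \ref{theorem:ball} applies to the steps $\ell+1,\dots,n$. It gives a point $y$ with
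$$\P(|g_{[1,\ell]}x-y|\le\rho)\ge\tau,\qquad\rho:=e^{-\lambda_n+\Lambda\ell+\eps n}.$$
Let $\mathcal G$ be the set of integer matrices $g$ with $\|g\|\le e^{\Lambda\ell}$ and $|gx-y|\le\rho$. By \eqref{eqn:tail}, $\P(g_{[1,\ell]}\in\mathcal G)\ge\tau/2$. By Lemma \ref{lemma:subspace} and the choice of $K$, the set $\mathcal G$ is not contained in a proper affine subspace.

So we can choose $h_0,\dots,h_{d^2}\in\mathcal G$ such that the $h_j-h_0$ form a basis of $M_d(\Q)$. By Cramer's rule there are integers $q\ge1$ and $n_j$, all of size $O(e^{d^2\Lambda\ell})$, with
$$q\cdot\mathrm{Id}=\sum_jn_j(h_j-h_0).$$
Since $|(h_j-h_0)x|\le2\rho$, we get $|qx|\ll e^{d^2\Lambda\ell}\rho$. For large $C$ it follows that $q\le(|a|/t)^C$ and that $x$ is within $e^{-\lambda_n+2\eps n}$ of $q^{-1}\Z^d$. This proves (1), after replacing $\eps$ by $\eps/2$.

For (2), let $x$ be irrational and take $\eps=c_0/2$. Fix $a\ne0$ and $0<t\le1/2$, and put $Q=\lfloor(|a|/t)^C\rfloor!$. Let $\E_k$ denote expectation conditioned on the first $k$ steps. By (1) and Lemma \ref{lemma:growth}(2), for all large $m$ and all $k\ge0$,
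\begin{equation}\label{eqn:conditional}
|\E_k\, e(\langle a,X_{k+m}\rangle)|<t\quad\text{unless}\quad|QX_k|\le Qe^{-c_0m/2}.
\end{equation}
As $Qx\ne0$, the case $k=0$ shows that the walk equidistributes.

For trajectories we use a standard form of the strong law. If $(V_k)$ is adapted and bounded in $L^2$, then for each fixed $m$
\begin{equation}\label{eqn:slln}
\frac1n\sum_{k<n}(V_{k+m}-\E_kV_{k+m})\to0\quad\text{almost surely},
\end{equation}
because the terms in each residue class modulo $m$ are martingale differences.

Let $V_k=|QX_k|^{-\theta/2}$, with $\theta$ from Lemma \ref{lemma:drift}. That lemma shows that $(V_k)$ is bounded in $L^2$. Together with Jensen's inequality, it also gives constants $m',C'$ with $\E_kV_{k+m'}\le V_k/2+C'$. By \eqref{eqn:slln},
$$\limsup_{n\to\infty}\frac1n\sum_{k<n}V_k\le2C'\quad\text{almost surely}.$$
So for a large fixed $m$, the exceptional indices $k$ in \eqref{eqn:conditional} have upper density at most $t$. Applying \eqref{eqn:slln} to $e(\langle a,X_k\rangle)$, we obtain
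$$\limsup_{n\to\infty}\Big|\frac1n\sum_{k<n}e(\langle a,X_k\rangle)\Big|\le2t\quad\text{almost surely}.$$
We let $t\to0$ along a sequence and conclude by Weyl's criterion. \qed

\section{Proof of Theorem \ref{theorem:affine}}\label{section:affine}

Every $g\in\SL_d(\Z)$ preserves $q^{-1}\Z^d$. So under (3), with positive probability $X_k\in y_k+q^{-1}\Z^d$ for all $k$. These cosets have $q^d$ points in $\TT^d$, and (2) follows. Under (2), every limit of the laws of $X_n$ has an atom, and (1) follows.

Assume (1). There are $a\ne0$ and $0<t\le1/2$ with $|\E\, e(\langle a,X_n\rangle)|\ge t$ for infinitely many $n$. Fix $k$, and apply Theorem \ref{theorem:ball} with $\eps=c_0/2$ to the steps $k+1,\dots,n$. We find balls of arbitrarily small radius which contain $X_k$ with probability at least $(t/|a|)^C$. By compactness, the law of $X_k$ has an atom of at least this mass. The bound does not depend on $k$, so (2) holds.

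It remains to deduce (3) from (2).

\begin{claim}\label{claim:trap}
Under (2), there are an integer $N\geq1$ and, for all large $k$, a set $F_k$ of $N$ atoms of $X_k$ such that
$$\sum_k\P(\gamma_k(F_{k-1})\ne F_k)<\infty.$$
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:trap}]
Let $\nu_k$ be the law of $X_k$, and let $M_k(j)=\max_{|F|=j}\nu_k(F)$. Since
\begin{equation}\label{eqn:step}
\nu_k(F)=\E\,\nu_{k-1}(\gamma_k^{-1}F)
\end{equation}
and $\gamma_k$ is a bijection, $M_k(j)$ is non-increasing in $k$. Hence the mass $M_k(j)-M_k(j-1)$ of the $j$-th largest atom converges, to $m_j$ say. We have $m_1\ge m_2\ge\cdots$ and $\sum_jm_j\le1$, and $m_1>0$ by (2).

Let $N$ be the largest index with $m_N=m_1$, and put $\Delta=(m_N-m_{N+1})/2>0$. For large $k$, the maximum $M_k(N)$ is attained at a unique set $F_k$, which consists of atoms. Every other set of $N$ points has mass at most $M_k(N)-\Delta$. By \eqref{eqn:step},
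$$M_k(N)\le M_{k-1}(N)-\Delta\,\P(\gamma_k^{-1}F_k\ne F_{k-1}).$$
Summing over $k$ proves the claim.
\end{proof}

Choose $k_0$ such that the sum in Claim \ref{claim:trap} over $k>k_0$ is less than $p_0$. For $k>k_0$ and each $s\in S_k$, there is then some $u$ with $sF_{k-1}+u=F_k$. So all $s\in S_k$ map the difference set $F_{k-1}-F_{k-1}$ onto $F_k-F_k$. It follows that $F_{k-1}-F_{k-1}$ is invariant under $\Gamma_{S_k}$, and each of its points is fixed by a subgroup of index at most $N^2$.

There are finitely many groups $\Gamma_{S_k}$, each finitely generated, and hence finitely many such subgroups. None of them fixes a non-zero vector of $\R^d$, so the fixed points of each in $\TT^d$ form a finite group. Therefore a single integer $q$ satisfies $F_k-F_k\subset q^{-1}\Z^d$ for all $k\ge k_0$.

Pick any $y_k\in F_k$ for $k\ge k_0$. The factors with $k>k_0$ in (3) are at least $\P(\gamma_k(F_{k-1})=F_k)$, so their product is positive. For the remaining factors we use the identity
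$$\P(X_k=y)=\sum_{y'}\P(X_{k-1}=y')\,\P(\gamma_k(y')=y).$$
Starting from the atom $y_{k_0}$, it lets us choose atoms $y_{k_0-1},\dots,y_0=x$ with $\P(\gamma_k(y_{k-1})=y_k)>0$ for all $k\le k_0$. This proves (3). \qed

\begin{proof}[Proof of Corollary \ref{cor:iid}]
Assume (3) of Theorem \ref{theorem:affine}. Put $z_k=qy_k$ and $\phi(z)=g_1z+qu_1$. The probabilities $\P(\phi(z_{k-1})=z_k)$ are positive and tend to $1$. If they exceed $1-p_0/2$ at both $k$ and $k'$, then $s(z_{k-1}-z_{k'-1})=z_k-z_{k'}$ for all $s\in S_1$. So $z_{k-1}-z_{k'-1}$ lies in the finite group of fixed points of $\Gamma_{S_1}$.

After replacing $q$ by a multiple, we may thus assume that $z_k=z$ for all large $k$. Then $\phi(z)=z$ almost surely. Since $\phi$ is injective, $z_k=z$ forces $z_{k-1}=z$, and so $qx=z$. Hence $qX_n=qx$ almost surely for all $n$.
\end{proof}

\end{document}
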